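\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cG}{\mathcal G}

\begin{document}

\title{Global bounds for large solutions of the perturbed defocusing cubic NLS in one space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the defocusing cubic nonlinear Schr\"odinger equation on the line with a
class of defocusing short range perturbations, which includes the cubic-quintic
equation. We prove that solutions with localized data decay like $t^{-1/2}$ and
have a modified scattering expansion. Neither the data nor the perturbation is
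assumed to be small. We also prove asymptotic completeness: a solution is
determined by its asymptotic profile, and the profiles which occur are exactly
those of the cubic equation.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the long time behavior of large solutions to nonintegrable
perturbations of the defocusing cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
iu_t+\frac12u_{xx}=u|u|^2
\end{equation}
on the real line. The perturbed equation is
\begin{equation}\label{pert}
iu_t+\frac12u_{xx}=u|u|^2+uF(|u|^2),\qquad u(0)=u_0 .
\end{equation}
The real function $F\in C^2((0,\infty))$ is assumed to be short range,
\begin{equation}\label{F1}
|F^{(j)}(s)|\lesssim s^{1+\delta-j}\quad (0<s\le1,\ j=0,1,2),\qquad \delta>\frac7{12},
\end{equation}
and defocusing,
\begin{equation}\label{F2}
0\le 2G(s)\le sF(s)\lesssim G(s)\quad (s>0),\qquad G(s):=\int_0^sF .
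\end{equation}
Any finite sum of terms $\mu u|u|^l$ with $\mu\ge0$ and $l>19/6$ is an allowed
perturbation. The main example is the cubic-quintic equation, $F(s)=s^2$.

The data will lie in the weighted spaces
$H^{m,1}=\{u\in H^m: xu\in L^2\}$, $m=0,1$. For small data the problem is well
understood, for either sign of the nonlinearity and all $\delta>0$. Solutions
decay like $t^{-1/2}$ and scatter after a logarithmic phase correction. This goes
back to Hayashi and Naumkin \cite{HN}, with other proofs by Lindblad--Soffer
\cite{LS} and Kato--Pusateri \cite{KP}. Our point of departure is the theorem of
Ifrim and Tataru \cite{IT}, which gives decay, asymptotics and completeness for
data small in $H^{0,1}$. See \cite{HN2} for lower weights and \cite{JS} for
higher order expansions.

For large data, Deift and Zhou \cite{DZ2} obtained the asymptotics of the
integrable equation \eqref{nls}. In \cite{DZ1} they treated the perturbation
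$\mu u|u|^l$ with $l>7/2$ and $H^{1,1}$ data, provided that $\mu$ is small in terms
of the data. Chen, Liu and Tian \cite{CLT} have revisited that theory for
spatially localized perturbations. Without integrability, solutions with a
prescribed large profile were constructed by Kawamoto--Mizutani \cite{KM} and
Shen--Wu \cite{SW}, and Cazenave--Naumkin \cite{CN} handled a class of large,
strongly oscillating initial data. For general large data, the pseudoconformal
law gives only the decay rate $t^{-1/3}$, and the completeness theorem of
Georgiev--Ozawa \cite{GO} takes the rate $t^{-1/2}$ as a hypothesis. To our
knowledge, sharp decay for all localized data has not been proved for any
nonzero $F$ as above.

Here we remove the smallness of the data from \cite{IT} and the smallness of the
coupling from \cite{DZ1}. As in \cite{KN,DZ1}, we follow the scattering data of
\eqref{nls} along the flow of \eqref{pert}. In place of a small parameter we use
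a priori decay, together with an estimate for the scattering map which is almost
linear in the size of the scattering data.

Let $L=x+it\partial_x$, and let $\cX_F$ be the set of all solutions of \eqref{pert}
on $(0,\infty)$ with $u,Lu\in C((0,\infty);L^2)$.

\begin{theorem}\label{main}
Assume \eqref{F1} and \eqref{F2}. In what follows $t\ge1$, the number $\epsilon>0$
is arbitrary, and the constants depend on $F$, $\epsilon$ and the solution.

a) (Global bounds) Let $u_0\in H^{1,1}$, or let $u_0\in H^{0,1}$ and
$|F'(s)|\lesssim s$ for $s\ge1$. Then, whatever the size of $u_0$, the solution of
\eqref{pert} exists for all positive times and belongs to $\cX_F$. Every
$u\in\cX_F$ satisfies
\begin{gather}
\|u(t)\|_{L^\infty}\lesssim t^{-\frac12},\label{point}\\
\|e^{-\frac{it}2\partial_x^2}u(t)\|_{H^{0,1}}\lesssim t^\epsilon.\label{energy}
\end{gather}

b) (Asymptotic behavior) Every $u\in\cX_F$ has a profile
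$W\in\bigcap_{s<1}H^s(\R)$ such that
\begin{align}
u(t,x)&=t^{-\frac12}e^{\frac{ix^2}{2t}}W(x/t)e^{-i|W(x/t)|^2\log t}
+O_{L^\infty}(t^{-\frac34+\epsilon})\cap O_{L^2_x}(t^{-\frac12+\epsilon}),\label{asy}\\
\hat u(t,\xi)&=e^{\frac{i\pi}4-\frac{it\xi^2}2}W(\xi)e^{-i|W(\xi)|^2\log t}
+O_{L^\infty}(t^{-\frac14+\epsilon})\cap O_{L^2_\xi}(t^{-\frac12+\epsilon}).\label{asy1}
\end{align}

c) (Asymptotic completeness) The map $u\mapsto W$ is one-to-one on $\cX_F$, and
its range does not depend on $F$. Thus equality of profiles defines a bijection
$u\mapsto u_+$ from $\cX_F$ onto the set $\cX_0$ of solutions of \eqref{nls} with
$H^{0,1}$ data. Moreover,
\begin{equation}\label{conj}
\|u(t)-u_+(t)\|_{L^2}\lesssim t^{-\frac12}.
\end{equation}
\end{theorem}

The proof occupies the next section, and most of it concerns \eqref{energy}.
After two preliminary subsections, we use a higher conservation law of
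\eqref{nls} to improve the a priori decay to almost $t^{-2/5}$. This suffices to
show that the scattering data stay bounded and converge uniformly. We deduce that
the Jost solutions grow at most like $t^\epsilon$, and then that the scattering map
is bi-Lipschitz in $L^2$ up to the same loss. Galilean invariance turns this into
\eqref{energy}. The last two subsections contain the asymptotics and the
completeness argument.

\begin{remark}
Solitons rule out such a theorem in the focusing case. On the other hand, we have
no reason to think that the threshold $7/12$ is sharp. The large data problem
for $0<\delta\le7/12$ is left open.
\end{remark}

\begin{remark}
In \cite{IT} the losses in \eqref{energy}--\eqref{asy1} and in the regularity of $W$
are proportional to the square of the size of the data; here they are
arbitrarily small. However, one step of our proof uses compactness, and we do not
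claim that the constants depend only on the norm of the data.
\end{remark}

\section{Proof of Theorem~\ref{main}}

We write $\|\cdot\|_p$ for the $L^p(\R)$ norm and $|\cdot|$ for the operator norm of
a matrix. Decreasing $\delta$ if necessary, we assume $\delta\le1$.

\subsection{Well-posedness and the pseudoconformal estimate}\label{s:wp}
For $t>0$ set
\[
w(t,x)=e^{-\frac{ix^2}{2t}}u(t,x),\qquad v(t,y)=t^{\frac12}w(t,ty).
\]
Then $\|v\|_2=\|u\|_2$ is conserved, $\|v_y\|_2=t\|w_x\|_2=\|Lu\|_2$, and
\begin{equation}\label{veq}
iv_t+\frac1{2t^2}v_{yy}=\frac1t|v|^2v+F(|v|^2/t)v .
\end{equation}
This equation is locally well-posed in $H^1$. With $s=|v|^2/t$, the
pseudoconformal law reads
\[
\mathcal E:=\int\frac{|v_y|^2}{2t}+\frac{|v|^4}2+t^2G(s)\,dy,\qquad
\frac{d\mathcal E}{dt}=-\int\frac{|v_y|^2}{2t^2}+t\big(sF(s)-2G(s)\big)\,dy .
\]
By \eqref{F2} we have $-Ct^{-1}\mathcal E\le\mathcal E'\le0$. Hence every local
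$H^1$ solution of \eqref{veq} extends to $(0,\infty)$ and defines an element of
$\cX_F$. Since $\|w\|_\infty^3\lesssim\|w\|_4^2\|w_x\|_2$, we also get
\begin{equation}\label{pc}
H(w):=\|w_x\|_2^2+\|w\|_4^4\lesssim t^{-1},\qquad \|u\|_\infty\lesssim t^{-\frac13}
\qquad(t\ge1).
\end{equation}

It is classical that $H^{1,1}$ data give global $H^{1,1}$ solutions. If
$|F'(s)|\lesssim s$ for large $s$, the nonlinearity is at most quintic. The $L^2$
theory then gives a unique local solution in $C_tL^2_x\cap L^6_{t,x}$, see \cite{C}.
For $u_0\in H^{0,1}$, Strichartz estimates for the linearized equation give
$Lu\in C_tL^2_x$ on the same interval. In both cases $u\in\cX_F$, which is the first
assertion of (a). For $F=0$ the $L^2$ theory is global, so $\cX_0$ is as
described in (c).

\subsection{The scattering transform}\label{s:ist}
For $u\in L^1\cap L^2$ and $z=\xi+i\eta$, let $S(x,y;z)$ be the propagator of
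\begin{equation}\label{dirac}
\psi_x=(iz\sigma+Q[u])\psi,\qquad
\sigma=\frac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
Q[u]=\begin{pmatrix}0&u\\ \bar u&0\end{pmatrix}.
\end{equation}
We have $\det S=1$ and $S(\bar z)=\sigma_1\overline{S(z)}\sigma_1$, where
$\sigma_1=Q[1]$. For an interval $J=[y,x]$ and $\eta\ge0$ define
\[
a_J=e^{iz|J|/2}S_{22},\qquad f_J=S_{12}/S_{22},\qquad g_J=S_{21}/S_{22}.
\]
Solutions of \eqref{dirac} satisfy $(|\psi_2|^2-|\psi_1|^2)_x=\eta|\psi|^2$. Apply
this to the second column of $S(\cdot,y)$ and to the first column of $S(\cdot,x)$.
We find that $|S_{12}|^2,|S_{21}|^2\le|S_{22}|^2-1$, so $|f_J|,|g_J|<1$ and
$|S|\le2|S_{22}|$. Integrating the logarithmic derivative of
$|\psi_2|^2-|\psi_1|^2$ for the same two columns gives
\begin{equation}\label{entropy}
\eta\int_J\frac{|f_{[y,s]}|^2}{1-|f_{[y,s]}|^2}\,ds\le\log|a_J|,\qquad
\eta\int_J\frac{|g_{[s,x]}|^2}{1-|g_{[s,x]}|^2}\,ds\le\log|a_J| .
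\end{equation}
In particular $|a_J|\ge1$. If $J'$ is adjacent to $J$ on the right, then
\begin{equation}\label{glue}
a_{J\cup J'}=a_Ja_{J'}(1+f_Jg_{J'}).
\end{equation}
By taking limits, $a_J$ is defined for all intervals, $f_J$ for left half-lines and
$g_J$ for right half-lines. These functions are bounded and analytic for $\eta>0$,
and continuous up to $\eta=0$. Also, $a_J\to1$ as $z\to\infty$.

For real $\xi$ the Jost matrix $T(x,\xi)$ and the scattering data are given by
\[
T_x=Q[e^{-ix\xi}u]\,T,\quad T(-\infty)=I,\qquad
T(+\infty)=\begin{pmatrix}\bar a&b\\ \bar b&a\end{pmatrix},\quad r=\frac b{\bar a}.
\]
Here $a=a_\R$, $|r|^2=1-|a|^{-2}$, and
$S(x,y)=e^{ix\xi\sigma}T(x)T(y)^{-1}e^{-iy\xi\sigma}$. As $T\in SU(1,1)$, we have
$|T^{-1}|=|T|$, and the entries of $T^{-1}$ and of $\bar T$ are, up to sign,
entries of $T$. To a potential $u$ at time $t$ we attach the quantities
\[
\cT=e^{\frac{it\xi^2}2\sigma}\,T(+\infty)\,e^{-\frac{it\xi^2}2\sigma},\qquad
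\tilde r=e^{\frac{it\xi^2}2}r=\frac{\cT_{12}}{\cT_{11}},\qquad
A=\sup_\xi|a|,\qquad B=\sup_{x,\xi}|T| .
\]
Finally, with $J_-=(-\infty,x]$ and $J_+=[x,\infty)$, let
\begin{equation}\label{mdef}
m(x,z)=\begin{pmatrix}a_{J_+}/a& a_{J_-}f_{J_-}\\ -a_{J_+}g_{J_+}/a& a_{J_-}\end{pmatrix}
\quad(\eta>0),\qquad m(x,\bar z)=\sigma_1\overline{m(x,z)}\sigma_1 .
\end{equation}
Then $\det m=1$, and $me^{ixz\sigma}$ solves \eqref{dirac}. The boundary values on the
real line are
\[
m_+=e^{ix\xi\sigma}T\begin{pmatrix}1&0\\-\bar r&1\end{pmatrix}e^{-ix\xi\sigma},\qquad
m_-=e^{ix\xi\sigma}T\begin{pmatrix}1&-r\\0&1\end{pmatrix}e^{-ix\xi\sigma}.
\]

We take the following facts from the literature \cite{BC,FT,DZ2}. Our conventions
are those of \cite{DZ2}, with time rescaled by a factor $2$.
\begin{enumerate}
\item[(S1)] For $u\in L^1\cap L^2$ one has $\int\log|a|\,d\xi=\pi\|u\|_2^2$. Hence
$\|r\|_2\lesssim\|u\|_2$ and, by the Poisson formula,
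$\log|a(z)|\le\|u\|_2^2/\eta$.
\item[(S2)] For $u\in H^{1,1}$ one has $r\in H^{1,1}$. The function $m(x,\cdot)-I$ is
bounded and belongs to the $L^2$ Hardy space of each half-plane, and
$zm_{12}(x,z)\to iu(x)$ as $z\to i\infty$.
\item[(S3)] The matrix $\cT$, and hence $a(z)$, is constant along $H^{1,1}$ solutions
of \eqref{nls}.
\item[(S4)] Every Schwartz function $r_*$ with $\|r_*\|_\infty<1$ is the function
$\tilde r$ of a Schwartz solution $u_*$ of \eqref{nls}. As $t\to\infty$, uniformly
in $x$,
\[
u_*(t,x)=t^{-\frac12}e^{\frac{ix^2}{2t}}W_*(x/t)e^{-i|W_*(x/t)|^2\log t}+O(t^{-\frac7{10}}),
\]
where $W_*$ is Lipschitz and $|W_*|^2=-\frac1{2\pi}\log(1-|r_*|^2)$.
\end{enumerate}
The expansion in (S4) is a special case of the main theorem of \cite{DZ2}. The
explicit formula given there expresses $W_*$ as $r_*$ times a smooth function which
grows at most polynomially, together with its derivative.

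We need two consequences. First, take $u_1,u_2\in H^{1,1}$ and set
$E=m_1m_2^{-1}$ and $d=r_1-r_2$. Then
\begin{equation}\label{jump}
\begin{split}
E_-&=e^{ix\xi\sigma}T_1\begin{pmatrix}1&-d\\0&1\end{pmatrix}T_2^{-1}e^{-ix\xi\sigma},\\
E_+-E_-&=e^{ix\xi\sigma}T_1\begin{pmatrix}0&d\\-\bar d&0\end{pmatrix}T_2^{-1}e^{-ix\xi\sigma}.
\end{split}
\end{equation}
By (S2), $E-I$ is the Cauchy integral of $E_+-E_-$. Therefore, for $2\le n<\infty$,
\begin{equation}\label{cauchy}
\|E_--I\|_{L^n_\xi}\le C_n\|E_+-E_-\|_{L^n_\xi},\qquad
u_1-u_2=\frac1{2\pi}\int(E_+-E_-)_{12}\,d\xi .
\end{equation}

Second, let $u$ be an $H^{1,1}$ solution of \eqref{pert}, and put $N=-iuF(|u|^2)$.
By Duhamel's formula, $u(t+h)$ differs from the cubic evolution of $u(t)$ by
$hN(t)+o(h)$ in $H^{1,1}$. Since $T(+\infty)$ is a smooth function of $u\in L^1$,
(S3) gives
\begin{equation}\label{flux}
\partial_t\cT=e^{\frac{it\xi^2}2\sigma}
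\Big(\int T(+\infty)T(x)^{-1}Q[e^{-ix\xi}N]\,T(x)\,dx\Big)e^{-\frac{it\xi^2}2\sigma}.
\end{equation}

\subsection{A second pseudoconformal estimate}\label{s:second}
Let $0<\theta\le1/200$. We say that $u\in H^{1,1}$ is \emph{$K$-admissible} at time
$t\ge1$ if $\|u\|_2\le K$ and $w=e^{-ix^2/2t}u$ splits as $w_1+w_2$, with $w_1\in H^2$ and
\begin{equation}\label{adm}
t^{\frac25}\|w\|_\infty+t^{\frac13}\|w\|_6+t^{\frac45}\|w_1'\|_\infty
+t^{\frac23}\|w_1'\|_3+t\|w_1''\|_2+t^{\frac23}\|w_2'\|_2\le Kt^\theta .
\end{equation}
For such $u$ we have $\|N\|_\infty\lesssim t^{-\frac25(3+2\delta)+5\theta}$. Interpolation
between $L^2$ and $L^6$ gives $\|N\|_1\lesssim t^{-\frac12-\delta+5\theta}$. The condition
$\delta>7/12$ says exactly that $\frac23-\frac25(3+2\delta)<-1$. We can therefore fix
$\theta$ and $c>0$ so that admissible functions satisfy
\begin{equation}\label{Nsmall}
t^{\frac23+2\theta}\|N\|_\infty+\|N\|_1+\|u\|_\infty^{2+2\delta}\lesssim_Kt^{-1-c}.
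\end{equation}

\begin{proposition}\label{p:adm}
Every $H^{1,1}$ solution of \eqref{pert} is $K$-admissible at all times $t\ge1$, where
$K$ depends only on $F$ and on a bound for $\|v(1)\|_{H^1}$.
\end{proposition}

We would like to apply the $H^2$ conservation law of \eqref{nls} to $w$, but $w$ is
only in $H^1$. We use instead a truncation of that law, built from $\log|a(i)|$ in
the spirit of the conserved energies of \cite{KT,KVZ}. Let
$\cN(q)=\|qq'\|_2^2+\|q\|_6^6$.

\begin{lemma}\label{l:Phi}
For small $c_0>0$, there is a $C^1$ functional $\Phi\ge0$ on
$\{q\in H^1:H(q)<c_0\}$ which is conserved by \eqref{nls} and has the following
properties, with $\lambda\approx\Phi(q)^{1/5}$.
\begin{enumerate}
\item[(i)] $\cN(q)\lesssim\Phi(q)\lesssim H(q)$.
\item[(ii)] $\|q\|_\infty\lesssim\lambda$, and $q=f+q_2$ with $f\in H^2$ and
\[
\|f'\|_\infty\lesssim\lambda^2,\qquad \|f'\|_3\lesssim\lambda^{\frac53},\qquad
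\|f''\|_2+\|q_2'\|_2\lesssim\lambda^{\frac52}.
\]
\item[(iii)] $d\Phi(q)[q]\le\min\{6\Phi,\,2\Phi+C\cN(q)\}+C\lambda\Phi$.
\item[(iv)] If $\kappa>0$ and $\kappa\|q\|_\infty\lesssim1$, then
$|d\Phi(q)[iqF(\kappa^2|q|^2)]|\lesssim(\kappa\|q\|_\infty)^{2+2\delta}\Phi$.
\end{enumerate}
\end{lemma}

We first show how the lemma implies the proposition.

\begin{proof}[Proof of Proposition~\ref{p:adm}]
Fix $\tau\ge1$ and let $\Lambda=C_0\tau^{2/3}$. For $1\le t\le\tau$ set
\[
\kappa=\Lambda/t,\qquad q(t,y)=\kappa^{-1}w(t,y/\kappa)=t^{\frac12}\Lambda^{-1}v(t,y/\Lambda).
\]
Then $\cN(q)=\kappa^{-5}\cN(w)$. Also $H(q)=\kappa^{-3}H(w)\lesssim t^2\Lambda^{-3}$ by
\eqref{pc}, so $H(q)<c_0$ if $C_0$ is large. By \eqref{veq},
\[
q_t=i\kappa^2\Big(\frac12q_{yy}-|q|^2q\Big)+\frac q{2t}-iqF(\kappa^2|q|^2).
\]
The first term generates a reparametrization of the flow \eqref{nls}. By Duhamel's
formula in $H^1$, as for \eqref{flux}, only the other two terms contribute to the
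derivative of $\Phi(t):=\Phi(q(t))$. Thus
\begin{equation}\label{Phiode}
\Phi'\le\frac1t\min\{3\Phi,\ \Phi+C\cN(q)\}+\omega\Phi,\qquad
\omega=Ct^{-1}(t^2\Lambda^{-3})^{\frac15}+Ct^{-\frac{2+2\delta}3}.
\end{equation}
As $\delta>1/2$, we have $\int_1^\tau\omega\,dt\lesssim1$.

Let $M(t)=1+\sup_{1\le s\le t}s^2\cN(w(s))$, which is locally bounded by \eqref{pc}.
Suppose that $\tau$ is so large that $\Lambda\le\tau^{3/4}$. On $[1,\Lambda]$ we use the
second entry of the minimum. Since $\Phi(1)\lesssim\Lambda^{-3}$ and
$\cN(q)\le t^3\Lambda^{-5}M(\Lambda)$ there, we get
$\Phi(\Lambda)\lesssim\Lambda^{-2}M(\Lambda)$. On $[\Lambda,\tau]$ we use the first entry,
and get $\Phi(\tau)\lesssim\tau^3\Lambda^{-5}M(\Lambda)$. By (i), at time $\tau$,
\[
\tau^2\cN(w)\lesssim\tau^2\kappa^5\Phi\lesssim M(\tau^{3/4}).
\]
For bounded $\tau$ this also holds, because $\kappa$ and $\Phi$ are then bounded.
Hence $M(\tau)\le CM(\tau^{3/4})$ for all $\tau$, and iteration gives
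$M(\tau)\lesssim\log^C(2+\tau)$.

At time $\tau$ we now have $\kappa\lambda\lesssim\tau^{-2/5}\log^C(2+\tau)$ and
$\kappa\approx\tau^{-1/3}$. Put $w_1(x)=\kappa f(\kappa x)$ and
$w_2(x)=\kappa q_2(\kappa x)$. Rescaling (i) and (ii) gives \eqref{adm}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:Phi}]
Since $\|q\|_\infty^3\lesssim H(q)$ is small, the Riccati equation
\begin{equation}\label{ricc}
f'+f=q-\bar qf^2
\end{equation}
has a unique solution with $\|f\|_\infty\le1$, by contraction. It depends smoothly
on $q$ as a map from $H^1$ to $H^2$. It satisfies $\|f\|_p\le2\|q\|_p$ for
$2\le p\le\infty$, and $\|f'\|_{H^1}\lesssim\|q'\|_2$. With $n=|f|^2$, define
\[
\Phi(q)=\int|q'|^2+|q|^4-|q|^2+\frac n{1-n}\,dx .
\]
If $q$ is Schwartz, then $f(x)=f_{(-\infty,x]}(i)$. The computation which gave
\eqref{entropy} then shows that the last term integrates to $\log|a(i)|$. So $\Phi$
is conserved, by (S3) and density.

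\emph{The leading part of $\Phi$.} Give $f,f',f''$ and their conjugates the weights
$1,2,3$. Let $O_k$ denote a finite sum of monomials of weight at least $k$, at most
quadratic in $f''$, whose coefficients are smooth functions of $f$. Solving
\eqref{ricc} for $q$ gives
\[
q=\frac f{1-n}+\frac{f'+f^2\bar f'}{1-n^2}=f+f'+nf+f^2\bar f'+n^2f+O_6 .
\]
Using $2\Re(f^2\bar f'^2)=n'^2-2n|f'|^2$, we compute
\begin{align*}
|q|^2&=n+n'+|f'|^2+2n^2+2nn'+3n^3+n'^2-2n|f'|^2+O_7,\\
|q|^4&=n^2+2nn'+n'^2+2n|f'|^2+4n^3+O_7,\\
|q'|^2&=|f'|^2+(|f'|^2)'+|f''|^2+2n|f'|^2+n'^2+O_7 .
\end{align*}
It follows that
\begin{equation}\label{Phiexp}
\Phi(q)=H_2(f)+\int O_7\,dx,\qquad H_2(f):=\int|f''|^2+6n|f'|^2+n'^2+2n^3\,dx,
\end{equation}
and likewise $\cN(q)=\cN(f)+\int O_7\,dx$.

We may assume $q\ne0$. Set $\lambda^5=H_2(f)\lesssim H(q)$ and
$\|h\|_X=\|h''\|_2+\lambda^{5/3}\|h\|_6$, so that $\|f\|_X\lesssim\lambda^{5/2}$. The
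Gagliardo--Nirenberg inequalities give
\begin{equation}\label{GN}
\|h\|_p\lesssim\lambda^{-\frac32-\frac1p}\|h\|_X\quad(6\le p\le\infty),\qquad
\|h'\|_p\lesssim\lambda^{-\frac12-\frac1p}\|h\|_X\quad(3\le p\le\infty).
\end{equation}
By H\"older's inequality, for $k\ge6$ the integral of an $O_k$ term is
$O(\lambda^{k-1})$, and its derivative with respect to $f$ in the direction $h$ is
$O(\lambda^{k-7/2}\|h\|_X)$. Hence $\Phi=\lambda^5+O(\lambda^6)$ and
$\cN(q)=\cN(f)+O(\lambda^6)$, which proves (i).

Next let $q_2=q-f=f'+\bar qf^2$. Then
$q_2'=f''+\bar q_2'f^2+\bar f'f^2+2\bar qff'$, so $\|q_2'\|_2\lesssim\lambda^{5/2}$.
The rest of (ii) follows from \eqref{GN}.

\emph{Variations of $\Phi$.} Let $\|h\|_Y=\|(1+\partial)^{-1}h\|_X$. Then
$\|h\|_Y+\|h'\|_Y\lesssim\|h\|_X$, and also $\|h\|_Y\le\|h'\|_2+\lambda^{5/3}\|h\|_6$.
We have the product bounds
\[
\|hk\|_X\lesssim\lambda^{-\frac32}\|h\|_X\|k\|_X,\qquad
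\|hk\|_Y\lesssim\lambda^{-\frac32}\|h\|_X\|k\|_Y .
\]
The first follows from \eqref{GN}. For the second, write $k=j+j'$ with
$\|j\|_X=\|k\|_Y$, use $hk=hj+(hj)'-h'j$, and estimate $\|(h'j)'\|_2$ and $\|h'j\|_6$ by
\eqref{GN}. From \eqref{ricc} we now get $\|q\|_Y\lesssim\lambda^{5/2}$.

A variation $\dot q$ induces a variation $\dot f$ with
\[
(1+\partial)\dot f+2\bar qf\dot f=\dot q-f^2\bar{\dot q}.
\]
Here $\|\bar qf\dot f\|_Y\lesssim\lambda^2\|\dot f\|_X$, so $\|\dot f\|_X\lesssim\|\dot q\|_Y$.
By \eqref{Phiexp},
\begin{equation}\label{dPhi}
|d\Phi(q)[\dot q]|\lesssim\lambda^{\frac52}\|\dot q\|_Y .
\end{equation}
For $\dot q=q$ the equation becomes $(1+\partial)(\dot f-f)=-2\bar qf\dot f$. Therefore
$\|\dot f-f\|_X\lesssim\lambda^{9/2}$ and $d\Phi(q)[q]=dH_2(f)[f]+O(\lambda^6)$. The four
terms of $H_2$ are nonnegative and have degrees $2,4,4,6$. This gives (iii).

For (iv), let $\cG(\zeta)=\zeta F(\kappa^2|\zeta|^2)$ and
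$\mu=(\kappa\|q\|_\infty)^{2+2\delta}$. For $|\zeta|\le2\|q\|_\infty$ we have
$|D\cG|\lesssim\mu$ and $|D^2\cG|\lesssim\mu/\|q\|_\infty$. Since
$\|f'\|_4^2\lesssim\|f\|_\infty\|f''\|_2$, it follows that
$\|\cG(f)\|_X\lesssim\mu\lambda^{5/2}$. The same inequality and $q_2=f'+\bar qf^2$ give
\[
\|(\cG(q)-\cG(f))'\|_2\lesssim\mu\|q_2'\|_2+\mu\|q\|_\infty^{-1}\|q_2f'\|_2
\lesssim\mu\lambda^{\frac52}.
\]
Finally $\|\cG(q)-\cG(f)\|_6\lesssim\mu\lambda^{5/6}$. So
$\|\cG(q)\|_Y\lesssim\mu\lambda^{5/2}$, and \eqref{dPhi} yields (iv).
\end{proof}

\subsection{Uniform bounds for the scattering data}\label{s:unif}
From now on constants may depend on $K$. We first show that, at frequency $\xi$,
an admissible potential reflects mainly near the ray $x=\xi t$. Set
\[
R=C_Kt^{\frac23+2\theta},
\]
where $C_K$ is large.

\begin{lemma}\label{l:tail}
Let $u$ be $K$-admissible at time $t$, and let $\xi\in\R$. If $[y,x]$ does not meet
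$(\xi t-R,\xi t+R)$, then $|S(x,y;\xi)|\le5/4$. Moreover,
\begin{equation}\label{tailL2}
\|T(\cdot,\xi)-T(\pm\infty,\xi)\|_{L^2(\pm(x-\xi t)>R)}\lesssim Bt^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $s=x-\xi t$ and $e^{-ix\xi}u=e^{i\phi}w=:\beta$, where $\phi'=s/t$. For
$|s|\ge R$ we use the approximate primitive of $\beta$ given by
\[
k=e^{i\phi}\Big(-\frac{it}sw+\frac{t^2}{s^2}w_1'\Big).
\]
By \eqref{adm}, $\sup|k|$ is small if $C_K$ is large. A computation gives
\begin{gather*}
|\beta-k'|\le\frac t{|s|}|w_2'|+\frac t{s^2}|w|+\frac{t^2}{s^2}|w_1''|+\frac{2t^2}{|s|^3}|w_1'|,\\
|\Re(\beta\bar k)|+|\beta||k|^2\lesssim\frac{t^2}{s^2}\big(|w||w_1'|+|w|^3\big).
\end{gather*}
The integrals of the right hand sides over $|s|\ge R$ are bounded by a multiple of
\[
\frac t{R^{1/2}}\|w_2'\|_2+\frac tR\|w\|_\infty+\frac{t^2}{R^2}\|w_1'\|_\infty
+\frac{t^2}{R^{3/2}}\big(\|w_1''\|_2+\|w\|_6\|w_1'\|_3+\|w\|_6^3\big),
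\]
which is also small. Now $V=(I+Q[k])^{-1}T$ solves
\[
V_x=\Omega V,\qquad
\Omega=(I+Q[k])^{-1}\big(Q[\beta-k']+\operatorname{diag}(\beta\bar k,\bar\beta k)\big).
\]
The Hermitian part of $\Omega$ is $O(|\beta-k'|+|\Re(\beta\bar k)|+|\beta||k|^2)$, and
the first claim follows. The same pointwise bounds show that $k$ and $s\Omega$ are
$O(t^2)$ in $L^2(|s|\ge R)$. Integrating from $\pm\infty$ and using Hardy's
inequality, we obtain \eqref{tailL2}.
\end{proof}

Gronwall's inequality on the remaining interval gives the crude bound
\begin{equation}\label{crude}
A\le B\le2\exp(2R\|u\|_\infty),
\end{equation}
which we use only for bounded times. The point of the next lemma is that the
right hand side does not involve $B$, and is almost linear in $A$.

\begin{lemma}\label{l:tame}
Let $u$ be $K$-admissible at time $t$. Then for all real $\xi$,
\[
\int|\varphi(x)|\,|T(+\infty)T(x)^{-1}|\,|T(x)|\,dx
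\lesssim A\|\varphi\|_1+RA\log(eA)\|\varphi\|_\infty .
\]
\end{lemma}

\begin{proof}
Let $J=[x_-,x_+]$, where $x_\pm=\xi t\pm2R$. By Lemma~\ref{l:tail}, the region
$x\notin J$ contributes $O(A\|\varphi\|_1)$, and it suffices to prove that
\[
\Theta(z):=\int_J|S(x_+,x;z)|\,|S(x,x_-;z)|\,dx
\]
is $O(RA\log(eA))$ at $z=\xi$.

By the same lemma, $|f_{(-\infty,x_-]}|$ and $|g_{[x_+,\infty)}|$ are at most $1/4$
at real points within distance $R/t$ of $\xi$. Suppose $|z-\xi|\le1/R$ and $\eta>0$.
The harmonic measure at $z$ of the rest of the real line is $O(t/R^2)$, which is
small. So both functions are at most $1/2$ at $z$. Two applications of
\eqref{glue} and the maximum principle give $|a_J(z)|\le4|a(z)|\le4A$.

Since $\eta|J|\le4$, another application of \eqref{glue}, followed by
\eqref{entropy}, yields
\[
\Theta(z)\lesssim\int_J|a_{[x_-,x]}a_{[x,x_+]}|\,dx
\le\int_J\frac{|a_J|}{1-|f_{[x_-,x]}|}\,dx\lesssim\frac{A\log(eA)}\eta .
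\]
Also $\Theta(\bar z)=\Theta(z)$. The function $\log\Theta$ is subharmonic, because
$\Theta$ is an integral of log-subharmonic functions. We average it over the circle
$|z-\xi|=1/R$. As $\log|\sin|$ is integrable, this gives the desired bound.
\end{proof}

\begin{proposition}\label{p:unif}
Let $u$ solve \eqref{pert} and be $K$-admissible on a time interval
$\mathcal I\subset[1,\infty)$. Suppose $A\le A_0$ at some time in $\mathcal I$. Then
for $s\le t$ in $\mathcal I$,
\[
A(t)\lesssim1,\qquad \|\tilde r(t)-\tilde r(s)\|_\infty\lesssim s^{-c},
\]
with constants depending only on $F$, $K$ and $A_0$.
\end{proposition}

\begin{proof}
By \eqref{flux}, \eqref{Nsmall} and Lemma~\ref{l:tame},
$\|\partial_t\cT\|_\infty\lesssim t^{-1-c}A\log(eA)$. Hence the derivative of
$\log\log(eA)$ is $O(t^{-1-c})$, and $A$ is bounded. Integrating the same
inequality then gives the second estimate.
\end{proof}

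\subsection{Bounds for the Jost solutions}\label{s:jost}
To control $B$, we compare $u$ with a smooth solution of the cubic equation.

\begin{lemma}\label{l:jost}
Given $\rho<1$ and $\epsilon>0$, there is $\epsilon_0=\epsilon_0(\rho,\epsilon)>0$ with the
following property. Let $r_*$ be a Schwartz function with $\|r_*\|_\infty\le\rho$. If
$u$ is $K$-admissible at time $t$ and $\|\tilde r-r_*\|_\infty\le\epsilon_0$, then
\[
B\le C(K,\rho,\epsilon,r_*)\,t^\epsilon .
\]
\end{lemma}

\begin{proof}
\emph{The comparison solution.} Let $u_*$ be as in (S4). We claim that its Jost
matrix satisfies $|T_*|\le B_0(\rho)$ for $t\ge t_*(r_*)$. It is essential here that
$B_0$ depends only on $\rho$.

Proposition~\ref{p:adm} and Lemma~\ref{l:tail} apply to $u_*$. So, for large $t$, it
suffices to bound the propagators within $|x-\xi t|\le t^{0.68}$. On this interval
(S4) gives
\[
u_*=\alpha t^{-\frac12}e^{\frac{ix^2}{2t}}+O(t^{-0.7}+t^{-0.82}\log t),
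\]
where $\alpha=W_*(\xi)e^{-i|W_*(\xi)|^2\log t}$ is bounded in terms of $\rho$. The error
tends to zero in $L^1$ of the interval, uniformly in $\xi$. For the main term we
repeat the proof of Lemma~\ref{l:tail} with $w=w_1=\alpha t^{-1/2}$. There
$|k|\le|\alpha|t^{1/2}/|s|$, and the Hermitian part of $\Omega$ is $O_\rho(t^{1/2}s^{-2})$
for $|s|\ge C(\rho)t^{1/2}$. For smaller $|s|$ we use Gronwall's inequality. Thus the
propagators of the main term are bounded in terms of $\rho$, and Duhamel's formula
proves the claim.

\emph{An $L^n$ bound.} By \eqref{crude} we may assume $t\ge t_*$. Fix $n>3+1/\epsilon$
and require $\epsilon_0\le(1-\rho)/2$, so that $A\lesssim1$. We apply \eqref{jump} and
\eqref{cauchy} to $u_1=u$ and $u_2=u_*(t)$. We get $|T|\le2B_0|E_-|$, and hence
\[
\|E_--I\|_{L^n_\xi}\le2C_nB_0^2\big(\epsilon_0\|E_--I\|_{L^n_\xi}+\|d\|_n\big).
\]
The left side is finite by (S2), and $\|d\|_n\lesssim1$ by (S1). Choosing
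$\epsilon_0\le(4C_nB_0^2)^{-1}$, we obtain $\|E_--I\|_{L^n_\xi}\lesssim1$. Consequently,
uniformly in $x$,
\begin{equation}\label{distr}
|\{\xi:|T(x,\xi)|\ge\ell\}|\lesssim\ell^{-n}\qquad(\ell\ge4B_0).
\end{equation}

\emph{The pointwise bound.} Choose $(x,\xi)$ with $|T(x,\xi)|\ge B/2$. If
$|x-\xi t|\ge R$, then $B\lesssim A\lesssim1$ by Lemma~\ref{l:tail}. Otherwise let
$x_-=\xi t-2R$. For $|\xi'-\xi|\le R/t$, the norms of $T(x,\xi')$ and $S(x,x_-;\xi')$
agree within a factor $5/4$. Duhamel's formula gives
$|\partial_\xi S(x,x_-)|\le2RB^4$. Hence $|T(x,\xi')|\ge B/8$ whenever
$|\xi'-\xi|\le(10RB^3)^{-1}$. By \eqref{distr}, either $B\le32B_0$ or
$B^{n-3}\lesssim R\lesssim t$.
\end{proof}

\subsection{$L^2$ bounds for the scattering map}\label{s:L2}
In this subsection $u_1,u_2$ are $K$-admissible at the same time $t$, and $B$ is the
larger of their two Jost bounds. We write $\Gamma$ for any quantity of the form
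$(B\log(2+t))^{C}$, with $C$ universal. The first step of the next proof is
inspired by the work of Bessonov and Denisov \cite{BD}, who relate $\log|a|$ to the
local oscillation of the transfer matrix.

\begin{lemma}\label{l:L2}
Let $p(x,\xi)$ be the product of an entry of $T_1$ and an entry of $T_2$. Then
\[
\Big\|\int e^{-ix\xi}p(x,\xi)\varphi(x)\,dx\Big\|_{L^2_\xi}\lesssim\Gamma\|\varphi\|_2,
\qquad\varphi\in L^1\cap L^2 .
\]
\end{lemma}

\begin{proof}
\emph{Regularity in $x$.} We claim that, for either potential and all $h>0$,
\begin{equation}\label{besov}
\sup_\xi\int|T(x+h,\xi)-T(x,\xi)|^2\,dx\lesssim B^Ch\log(1+h).
\end{equation}
Let $J=[x,x+h]$. By the maximum principle, for $\eta\ge0$ we have $|a_{J'}|\le B^2$
for every interval $J'$, and $1\le|m_{22}|\le B$. For $\eta>0$, the formula
$S(x+h,x)=m(x+h)e^{ihz\sigma}m(x)^{-1}$ gives
\[
a_J=\frac{m_{22}(x+h)}{m_{22}(x)}\big(1+m_{12}(x)m_{21}(x)\big)-e^{ihz}m_{21}(x+h)m_{12}(x).
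\]
In view of \eqref{mdef}, this implies
\[
0\le\log|a_J|\le\log\frac{|m_{22}(x+h)|}{|m_{22}(x)|}
+B^4|f_{(-\infty,x]}|\big(|g_{[x,\infty)}|+|g_{[x+h,\infty)}|\big).
\]
The improper integral in $x$ of the first term is $h\log|a|$. The second term is
controlled by \eqref{entropy}. Using also (S1) for the potential $u1_J$, we obtain
\[
\int\log|a_J(\xi+i\eta)|\,dx\lesssim h\min\{B^5,\eta^{-1}\},\qquad\eta\ge1/h .
\]
The analytic function $\log a_J$ vanishes at $i\infty$ and has nonnegative real part.
The Schwarz--Pick lemma therefore gives $|\partial_z\log a_J|\le\eta^{-1}\log|a_J|$.
We integrate this over $\eta\ge1/h$ and use $|a_J-1|\le B^2|\log a_J|$. The result is
\begin{equation}\label{aJ}
\sup_\xi\int|a_J(\xi+i/h)-1|\,dx\lesssim B^7h\log(1+h).
\end{equation}

The Picard series shows that $a_J(z)-1=\int_0^he^{izs}k_J(s)\,ds$ with $k_J\in L^1$.
Fix $\chi\in C_c^\infty$ with $\chi(s)=e^s$ on $[0,1]$, and write
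$k_J=\chi(s/h)\,e^{-s/h}k_J$. We see that on the real line $a_J-1$ is the
convolution of $a_J(\cdot+i/h)-1$ with a kernel which is independent of $x$ and is
$O(1)$ in $L^1$. So \eqref{aJ} also holds with $\xi$ in place of $\xi+i/h$. For real
$\xi$,
\[
|T(x+h)T(x)^{-1}-I|^2\lesssim|a_J-1|^2+|a_J|^2-1\lesssim B^2|a_J-1|,
\]
and \eqref{besov} follows.

\emph{The operator bound.} Let $\chi_0$ be smooth, equal to $0$ on $(-\infty,-1]$ and
to $1$ on $[1,\infty)$. Write
\[
p=p(-\infty,\xi)+\big(p(+\infty,\xi)-p(-\infty,\xi)\big)\chi_0\Big(\frac{x-\xi t}{\sqrt t}\Big)+\tilde p .
\]
The first two terms give operators of norm $O(B^2)$. This follows from Plancherel's
theorem and, after rescaling to $t=1$, from the Calder\'on--Vaillancourt theorem.

Let $\tilde p_h$, $h\in2^{\mathbb Z}$, be the Littlewood--Paley piece of $\tilde p$ with
$x$-frequencies of size between $1/(2h)$ and $2/h$. The bound \eqref{besov} holds for
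$\tilde p$ as well, and $\|\tilde p(\cdot,\xi)\|_2\lesssim B^2t^2$ by \eqref{tailL2}. Hence
\[
\sup_\xi\|\tilde p_h(\cdot,\xi)\|_2\lesssim B^C\min\{(h\log(1+h))^{\frac12},t^2\}.
\]
By Parseval's identity,
\[
\Big|\int e^{-ix\xi}\tilde p_h\varphi\,dx\Big|
\le\|\tilde p_h(\cdot,\xi)\|_2\,\|\hat\varphi\|_{L^2(\xi-2/h,\,\xi+2/h)}.
\]
The last factor has $L^2_\xi$ norm $2h^{-1/2}\|\varphi\|_2$. To finish, we note that
\[
\sum_{h\in2^{\mathbb Z}}\min\{\log^{\frac12}(1+h),\,t^2h^{-\frac12}\}\lesssim\log^{\frac32}(2+t).
\qedhere
\]
\end{proof}

Let $D=\|\cT_1-\cT_2\|_{L^2_\xi}$. We apply the lemma to the identity
\[
T_2(x)-T_1(x)=T_1(x)\int_{-\infty}^xT_1^{-1}Q[e^{-iy\xi}(u_2-u_1)]\,T_2\,dy .
\]
We also apply its adjoint to the formula for $u_1-u_2$ in \eqref{cauchy}, using
\eqref{jump} and $|d|\lesssim|\cT_1-\cT_2|$. This gives
\begin{equation}\label{bilip}
D+\sup_x\|T_1(x)-T_2(x)\|_{L^2_\xi}\lesssim\Gamma\|u_1-u_2\|_2,\qquad
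\|u_1-u_2\|_2\lesssim\Gamma D .
\end{equation}

In particular we may compare $u$ with its Galilean transform
$u^h=e^{ihx-ih^2t/2}u(t,x-ht)$. This transform replaces $w$ by $w(\cdot-ht)$ and $\cT$
by $\cT(\cdot-h)$. It preserves $B$, admissibility and the equation \eqref{pert}.
Dividing \eqref{bilip} by $|h|$ and taking the supremum over $h$, we obtain
\begin{equation}\label{Z}
\Gamma^{-1}\|Lu\|_2\lesssim Z\lesssim\Gamma\|Lu\|_2,\qquad Z:=\|\partial_\xi\cT\|_{L^2_\xi}.
\end{equation}

\begin{proposition}\label{p:stab}
Let $u_1,u_2$ solve \eqref{pert} and be $K$-admissible on an interval
$\mathcal I\subset[1,\infty)$. Suppose that $B(t)\le K't^\epsilon$ on $\mathcal I$, where
$\epsilon$ is small compared with $c$. Then for all $s,t\in\mathcal I$, in either
order,
\[
D(t)\lesssim D(s),\qquad Z(t)\lesssim Z(s),
\]
where $Z$ refers to either solution. The constants do not depend on $\mathcal I$.
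\end{proposition}

\begin{proof}
We subtract the two equations \eqref{flux}. The term containing $N_1-N_2$ is
estimated by Lemma~\ref{l:L2}. The terms containing a difference of Jost matrices
are estimated by Minkowski's inequality and \eqref{bilip}. With \eqref{Nsmall}, we
get
\[
\|\partial_t(\cT_1-\cT_2)\|_{L^2_\xi}
\lesssim\Gamma\sum_{j=1,2}\big(\|u_j\|_\infty^{2+2\delta}+\|N_j\|_1\big)\|u_1-u_2\|_2
\lesssim t^{-1-c+C\epsilon}D .
\]
Gronwall's inequality gives the first claim. The second is the case $u_2=u_1^h$,
after dividing by $|h|$.
\end{proof}

\subsection{Proof of the energy bound}\label{s:energy}
Let $u\in\cX_F$. Choose Schwartz functions $v_k(1)\to v(1)$ in $H^1$, and let $u_k$ be
the corresponding $H^{1,1}$ solutions. By \eqref{pc} and Gronwall's inequality,
$u_k(t)\to u(t)$ in $L^2$ for each $t\ge1$. All constants below are independent
of $k$.

By Proposition~\ref{p:adm}, the $u_k$ are admissible with a common $K$. By
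\eqref{crude} at $t=1$ and Proposition~\ref{p:unif}, there is $\rho<1$ with
$\|\tilde r_k(t)\|_\infty\le\rho$ for all $t\ge1$. Given a small $\epsilon$, take
$\epsilon_0$ from Lemma~\ref{l:jost}. Then take $t_0$ so large that
\[
\|\tilde r_k(t)-\tilde r_k(t_0)\|_\infty\le\epsilon_0/4,\qquad t\ge t_0 .
\]
At the fixed time $t_0$, the bounds \eqref{crude}, \eqref{bilip} and \eqref{Z} show
that the sequence $\tilde r_k(t_0)$ is Cauchy in $L^2$ and bounded in $H^1$. It
therefore converges uniformly to an $H^1$ function. Mollifying and truncating the
limit, we find a single Schwartz function $r_*$ with $\|r_*\|_\infty\le\rho$ such that
\begin{equation}\label{close}
\|\tilde r_k(t)-r_*\|_\infty\le\epsilon_0/2\qquad\text{for $t\ge t_0$ and all large $k$.}
\end{equation}
Now Lemma~\ref{l:jost}, together with \eqref{crude} for $t\le t_0$, gives
$B_k(t)\lesssim t^\epsilon$ for all $t\ge1$. By Proposition~\ref{p:stab} and \eqref{Z},
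\begin{equation}\label{Zk}
Z_k(t)\lesssim Z_k(1)\lesssim1,\qquad\|Lu_k(t)\|_2\lesssim t^{C\epsilon}.
\end{equation}
Here $C$ is universal and $\epsilon$ is arbitrary. Letting $k\to\infty$ proves
\eqref{energy}.

If $\tilde u$ is a second element of $\cX_F$, we can apply Proposition~\ref{p:stab}
and \eqref{bilip} to the two approximating sequences. In the limit we obtain, for
every $\epsilon>0$,
\begin{equation}\label{unique}
\|u(1)-\tilde u(1)\|_2\lesssim t^\epsilon\|u(t)-\tilde u(t)\|_2,\qquad t\ge1 .
\end{equation}

\subsection{Pointwise decay and the asymptotic expansion}
Once \eqref{energy} is known, the ODE argument of \cite{HN,IT} needs no
smallness. We recall it, allowing $\epsilon$ to change from line to line.

Let $U=e^{\frac i{2t}\partial_y^2}$ and $\gamma=Uv$, so that
$\hat u(t,\xi)=e^{\frac{i\pi}4-\frac{it\xi^2}2}\gamma(t,\xi)$. The Cauchy--Schwarz
inequality and Plancherel's theorem give
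\begin{equation}\label{U}
\|(U-1)h\|_\infty\lesssim t^{-\frac14}\|h'\|_2,\qquad
\|(U-1)h\|_2\lesssim t^{-\frac12}\|h'\|_2 .
\end{equation}
By \eqref{veq}, we have $i\gamma_t=t^{-1}|\gamma|^2\gamma+\mathcal R$, where
\[
\mathcal R=t^{-1}(U-1)(|v|^2v)+t^{-1}(|v|^2v-|\gamma|^2\gamma)+U\big(vF(|v|^2/t)\big).
\]
Since $\|v\|_{H^1}\lesssim t^\epsilon$, the last term is $O(t^{-1-\delta+\epsilon})$ in
$H^1$. With \eqref{U} we get $\|\mathcal R\|_\infty\lesssim t^{-\frac54+\epsilon}$ and
$\|\mathcal R\|_2\lesssim t^{-\frac32+\epsilon}$. As
$|\partial_t|\gamma||\le|\mathcal R|$, the function $\gamma$ is uniformly bounded. By
\eqref{U} so is $v$, which is \eqref{point}.

The time derivative of $\gamma e^{i|\gamma|^2\log t}$ is $O((1+\log t)|\mathcal R|)$.
Hence this function has a limit $W$, and
\[
W=\gamma e^{i|\gamma|^2\log t}+O_{L^\infty}(t^{-\frac14+\epsilon})\cap O_{L^2}(t^{-\frac12+\epsilon}).
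\]
Together with \eqref{U}, this gives \eqref{asy} and \eqref{asy1}. The first term on the
right is $O(t^\epsilon)$ in $H^1$. Taking $t=4^j$, we see that the part of $W$ at
frequency $2^j$ is $O(2^{-j(1-2\epsilon)})$ in $L^2$. Thus $W\in H^s$ for all $s<1$.
This proves (a) and (b).

\subsection{Asymptotic completeness}
If two elements of $\cX_F$ have the same profile, then their difference is
$O(t^{-1/2+\epsilon})$ in $L^2$, and they coincide by \eqref{unique}.

Now let $F$ and $\tilde F$ both satisfy \eqref{F1} and \eqref{F2}; either may be zero.
Given $u\in\cX_F$, we construct $\tilde u\in\cX_{\tilde F}$ with
$\|u(t)-\tilde u(t)\|_2\lesssim t^{-1/2}$. Such a $\tilde u$ has the same profile as $u$,
so this will prove the rest of (c).

We keep the notation of Section~\ref{s:energy}, with $\epsilon$ fixed and small
compared with $\theta$ and $c$. Let $\tilde u_k$ be the global $H^{1,1}$ solution of the
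equation with nonlinearity $\tilde F$ which agrees with $u_k$ at time $t=k$. We
claim that there is $t_1$, independent of $k$, such that for all large $k$,
\begin{equation}\label{boot}
\|L\tilde u_k(t)\|_2\le t^\theta,\qquad t_1\le t\le k .
\end{equation}
By \eqref{Zk}, this holds strictly at $t=k$. Suppose it holds on $[s,k]$ for some
$s\ge t_1$. On that interval $\|\tilde u_k\|_\infty\lesssim t^{-(1-\theta)/2}$. So
$\tilde u_k$ is admissible, with $w_1=0$ and a constant which depends only on the
mass. If $t_1$ is large, Proposition~\ref{p:unif} and \eqref{close} show that the
function $\tilde r$ of $\tilde u_k$ stays within $\epsilon_0$ of $r_*$ on $[s,k]$.
Lemma~\ref{l:jost} then bounds its Jost matrix by $Ct^\epsilon$. By
Proposition~\ref{p:stab}, \eqref{Z} and \eqref{Zk},
\[
\|L\tilde u_k(t)\|_2\lesssim t^{C\epsilon}Z_k(k)\lesssim t^{\theta/2},\qquad s\le t\le k .
\]
The constant does not depend on $s$, $k$ or $t_1$. For large $t_1$ this improves
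\eqref{boot}, and the claim follows by continuity.

On $[t_1,k]$ both $u_k$ and $\tilde u_k$ now satisfy
\[
\|N\|_2\lesssim t^{-(1-\theta)(1+\delta)}\le t^{-1.55}.
\]
By \eqref{flux} and Lemma~\ref{l:L2}, both have
$\|\partial_t\cT\|_{L^2_\xi}\lesssim t^{-1.55+C\epsilon}$. Their matrices $\cT$ agree at
$t=k$. Integrating back from that time and using \eqref{bilip}, we obtain
\begin{equation}\label{diffk}
\|u_k(t)-\tilde u_k(t)\|_2\lesssim t^{-\frac12},\qquad t_1\le t\le k .
\end{equation}

Finally, let $\tilde v_k$ correspond to $\tilde u_k$ as in Section~\ref{s:wp}. By
\eqref{boot} and \eqref{veq}, on bounded time intervals $\tilde v_k$ is bounded in
$H^1$ and $\partial_t\tilde v_k$ is bounded in $H^{-1}$. A subsequence therefore
converges locally uniformly on $[t_1,\infty)\times\R$ to a solution in
$L^\infty_{loc}H^1$. By Duhamel's formula the limit is continuous in $H^1$, and by
Section~\ref{s:wp} it defines an element $\tilde u$ of $\cX_{\tilde F}$. The bound
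\eqref{diffk} passes to the limit by Fatou's lemma, and for $1\le t\le t_1$ it
follows from conservation of mass. This gives \eqref{conj} and completes the proof
of Theorem~\ref{main}. \qed

\end{document}
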